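\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Imag}{Im}
\DeclareMathOperator{\Real}{Re}

\def\CC{{\mathbb C}}
\def\FF{{\mathbb F}}
\def\QQ{{\mathbb Q}}
\def\RR{{\mathbb R}}
\def\ZZ{{\mathbb Z}}
\def\cF{{\mathcal F}}
\def\cO{{\mathcal O}}
\def\cQ{{\mathcal Q}}
\def\fq{{\mathfrak q}}
\def\Qbar{{\overline{\QQ}}}
\def\Fbar{{\overline{\FF}}}
\def\Abar{{\overline{A}}}

\begin{document}
\title{Infinitely many primes with a given Frobenius field}
\author{Claude}
\date{Autonomous unpublished manuscript}

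\begin{abstract}
Let $E/\QQ$ be an elliptic curve without complex multiplication, and let $K$
be an imaginary quadratic field. The Lang--Trotter conjecture predicts that $K$
is the Frobenius field of $E$ at infinitely many primes. We prove this
when the sign and the $2$-adic square class of the discriminant $\Delta$ of $E$
are suitably related to $K$, and also when $K = \QQ(\sqrt{\Delta})$.
For every $K$ this covers a positive proportion of all elliptic curves
over $\QQ$, including curves whose Galois image is as large as possible.
At least $90\%$ of all elliptic curves over $\QQ$ are covered for some $K$.
\end{abstract}

\maketitle

\section{Introduction}

Let $E/\QQ$ be an elliptic curve without complex multiplication, let $\Delta$
be the discriminant of a Weierstrass equation for $E$, and let $K$ be an
imaginary quadratic field. Our main result is:

\begin{theorem} \label{MainThm}
Suppose that one of the following holds:
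\begin{enumerate}
\item[(A)] $\Delta > 0$, and $2$ is unramified in $K(\sqrt{\Delta})$;
\item[(B)] $\Delta < 0$, and the extension $K(\sqrt{\Delta})/K$ is ramified above $2$;
\item[(C)] $\Delta < 0$, and $K = \QQ(\sqrt{\Delta})$.
\end{enumerate}
Then $K$ is the Frobenius field of $E$ at infinitely many primes. For large $x$,
the number $\pi_{E,K}(x)$ of such primes up to $x$ satisfies
\begin{equation*}
\pi_{E,K}(x) \ \gg_{E,K} \ \frac{\log x}{\log\log x} \ .
\end{equation*}
\end{theorem}

\noindent The Frobenius field at a prime $p$ of good reduction is
$\QQ(\sqrt{a_p^2-4p}\,)$, where $a_p = p+1-\#E(\FF_p)$. The hypotheses involve
$\Delta$ only modulo squares, so they do not depend on the equation chosen.

No torsion point, isogeny or other level structure is required. For instance,
the curve $y^2+y = x^3-x$ has $\Delta = 37$, and its mod $\ell$ representation
is surjective for every prime $\ell$ (\cite{Serre}, \S5.5).
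By (A), each imaginary quadratic field of odd discriminant is its Frobenius field
infinitely often. We will also deduce:

\begin{corollary} \label{MainCor}
Order the elliptic curves over $\QQ$ by naive height.
\begin{enumerate}
\item[(a)] For every imaginary quadratic field $K$, a positive proportion of them
have Frobenius field $K$ at infinitely many primes.
\item[(b)] At least $90\%$ of them have some Frobenius field which occurs at
infinitely many primes.
\item[(c)] For the curve $y^2 = x(x+4)(x+9)$, every imaginary quadratic field is the
Frobenius field at infinitely many primes.
\end{enumerate}
\end{corollary}

The proof uses the product formula, a spacing property of singular moduli at all
places, and the theory of ring class fields. Here is an outline in cases (A) and (B).
Let $j_E$ be the $j$-invariant of $E$, and let $j_f$ be that of the order of
conductor $f$ in $K$. By the product formula,
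\begin{equation} \label{Intro1}
h(j_E-j_f) \ = \ \frac{1}{[\QQ(j_f):\QQ]} \sum_{p \le \infty} \
\sum_{\iota : \QQ(j_f) \hookrightarrow \Qbar_p}
\log^+ \frac{1}{|j_E-\iota(j_f)|_p} \ ,
\end{equation}
and the left side is $\gg \log f$. A good prime which contributes to the right side
either splits in $K$, and then has Frobenius field $K$, or else is supersingular.
The difficulty is to show that the supersingular primes do not account for
everything. For a suitable arithmetic progression of conductors $f$, we prove that
\begin{equation} \label{Intro2}
d \, (j_E-1728)(j_f-1728) \quad \text{is a square in $\QQ(j_f)$} \ ,
\end{equation}
where $d$ is the discriminant of $K$. At a large inert prime $p$, this prevents any
conjugate of $j_f$ lying in $\QQ_p$ from being congruent to $j_E$. The conjugates
which are $p$-adically close to $j_E$ therefore never occur alone, and the spacing
property limits how often two singular moduli can be close to each other.
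It follows that the supersingular primes, the bad primes and $\infty$ together
contribute $o(\log f)$ to (\ref{Intro1}) for a positive proportion of all $f$.
Each such $f$ supplies its own prime with Frobenius field $K$.

\vskip .1 in
Theorem~\ref{MainThm} concerns the following conjecture \cite{LT}.

\begin{conjecture} {\bf (Lang--Trotter)} \label{ConjLT}
For every $E/\QQ$ without complex multiplication and every imaginary quadratic
field $K$, there is a constant $C_{E,K} > 0$ such that
$\pi_{E,K}(x) \sim C_{E,K} \sqrt{x}/\log x$.
In particular, $K$ is the Frobenius field of $E$ at infinitely many primes.
\end{conjecture}

We call the last assertion the weak Lang--Trotter conjecture.
Upper bounds for $\pi_{E,K}(x)$ have been studied extensively
(see \cite{CFM}, \cite{CD}, \cite{Zywina}, \cite{TZ}), but we know of no published
proof that $\pi_{E,K}(x)$ is unbounded for any pair $(E,K)$. The closest results
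do not separate ordinary primes from supersingular ones.
Charles \cite{Charles} showed that an elliptic curve over a number field either has
infinitely many supersingular primes, or has every $K$ as Frobenius field infinitely
often. Over $\QQ$ the first alternative always holds, by Elkies \cite{Elkies1}.
For certain pairs $(E,K)$, Wang \cite{Wang} proved that either $\pi_{E,K}(x)$ has a
lower bound of logarithmic type, or there are infinitely many supersingular primes at
which $K$ embeds in the endomorphism algebra. The preprint \cite{Isog} gives a lower
bound, for every pair, on the number of primes of either kind at which $K$ so embeds.

Theorem~\ref{MainThm} proves the weak conjecture unconditionally for the pairs it
covers. It does not cover all pairs, and its lower bound is far smaller than the
conjectured asymptotic.

\vskip .1 in
The rest of the paper has two sections. In the first, we prove a general criterion
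for the weak Lang--Trotter conjecture. In the second, we verify the criterion under
each of (A), (B) and (C).

We keep the following notation throughout. View $K \subset \Qbar \subset \CC$.
For $f \ge 1$, let $\cO_f \subset K$ be the order of discriminant $df^2$,
and put $j_f = j(\CC/\cO_f)$. This is a real algebraic integer, and $H_f = K(j_f)$ is
the ring class field of conductor $f$. The conjugates of $j_f$ over $\QQ$ form the
set $J_f$ of singular moduli of discriminant $df^2$. We regard $J_f$ as a subset of
$\Qbar_p$ for each $p \le \infty$, where $\Qbar_{\infty} = \CC$. The sets $J_f$ are
pairwise disjoint and do not contain $j_E$; also $j_E \ne 0, 1728$.
Put $h_f = \#J_f$. The class number formula (\cite{Cox}, Theorem 7.24) gives
\begin{equation} \label{ClassNo}
h_f \ \ge \ \varphi(f)/3 \ \gg \ f/\log\log f \qquad \text{for large $f$} \ .
\end{equation}
The absolute value $|\cdot|_p$ on $\Qbar_p$ extends the usual one on $\QQ$, and
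$\ord_p(p) = 1$. We write $h$ for the absolute logarithmic Weil height, and set
$\log^+ x = \max(0,\log x)$ and
\begin{equation*}
\lambda_p(y) \ = \ \log^+ \frac{1}{|j_E-y|_p} \qquad (y \in \Qbar_p, \ y \ne j_E) \ .
\end{equation*}
Implied constants may depend on $E$, $K$ and other fixed data, but never on the
conductor $f$ or on the parameter $X$ which bounds it.

\section{\bf A criterion for the weak Lang--Trotter conjecture.}

\subsection{\bf The infinitude theorem}

To treat all three cases together, we allow the $j$-line to be replaced by a
rational cover of it. By an odd multiple of $M$ we mean an integer $Mm$ with
$m \ge 1$ odd.

\begin{theorem} \label{Criterion}
Let $\Phi \in \QQ(T)$ be nonconstant, and let $t \in \Qbar$ satisfy $\Phi(t) = j_E$.
Let $M \ge 1$ be an integer and $S$ a finite set of primes. Suppose that for each odd
multiple $f$ of $M$ there is a $t_f \in \Qbar$ with $\Phi(t_f) = j_f$, having the
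following property: for each prime $p \notin S$ which is inert in $K$, and each
embedding $\iota : \Qbar \hookrightarrow \Qbar_p$,
\begin{equation} \label{Sep}
\iota(j_f) \in \QQ_p \quad \Longrightarrow \quad |\iota(t-t_f)|_p \ \ge \ 1 \ .
\end{equation}
Then $\pi_{E,K}(x) \gg \log x/\log\log x$ for large $x$. Moreover, the set of $f$ for
which $\cO_f$ is the endomorphism ring of an ordinary reduction of $E$ has positive
lower density.
\end{theorem}

We will use three known results. For the first, see (\cite{Lang}, Chapter 13, \S4).

\begin{proposition} \label{Deuring} {\rm (Deuring)}
Let $p$ be a prime, let $y \in J_f$, and let $\Abar/\Fbar_p$ be an elliptic curve whose
$j$-invariant is the reduction of $y$. If $p$ does not split in $K$, then $\Abar$ is
supersingular. If $p$ splits in $K$, then $\Abar$ is ordinary and
$\End(\Abar) \cong \cO_{f'}$, where $f'$ is the prime-to-$p$ part of $f$.
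\end{proposition}

The second rests on work of Colmez and Nakkajima--Taguchi; see \cite{Habegger} or
(\cite{BHK}, \S4).

\begin{proposition} \label{HeightBd}
For all sufficiently large $f$, one has $h(j_f) \gg \log f$.
\end{proposition}

The third combines \cite{Elkies2} with (\cite{Zywina}, Theorem 1.3(ii)).
Both bounds are unconditional.

\begin{proposition} \label{Sparse} {\rm (Elkies, Kaneko, Murty; Zywina)}
Let $E/\QQ$ have no complex multiplication. Then $E$ has $O(x^{3/4})$ supersingular
primes up to $x$, and $\pi_{E,K}(x) \ll x (\log\log x)^2/(\log x)^2$.
\end{proposition}

The local estimates come from the next proposition, which is proved in
\S\ref{SecSpacing}. Write $J(X) = \bigcup_{f \le X} J_f$.

\begin{proposition} \label{Spacing} {\rm (Spacing of singular moduli)}
Let $X \ge 2$.

{\rm (a)} We have $\#J(X) \ll X^2$ and
$\sum_{y \in J(X)} \log^+|y|_{\infty} \ll X^2 \log X$. There are constants
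$C > 0$ and $0 < r_0 < 1$, independent of $X$, such that for $0 < r \le r_0$,
\begin{equation*}
\#\{y \in J(X) : |j_E-y|_{\infty} \le r\} \ \le \ \max(1, \, C X^2 r^2) \ .
\end{equation*}

{\rm (b)} Let $p$ be a prime which does not split in $K$, and let $e \ge 0$ and
$n \ge 1$ be integers. Let $Y \subset J(X)$ be a set of singular moduli whose
conductors $f$ satisfy $\ord_p(f) = e$. Suppose that $\ord_p(y-y') > 12(n-1)$ for all
$y, y' \in Y$. Then
\begin{equation*}
\#Y \ \le \ \nu \cdot \max\Big(1, \, \frac{16 |d| X^2}{p^n}\Big) \ ,
\end{equation*}
where $\nu = 1$ if $e = 0$, and $\nu = 2p^e$ if $e > 0$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{Criterion}]
We begin by comparing distances on the cover with distances on the $j$-line.
Write $\Phi(T) - j_E = (T-t)\Psi(T)$, where $\Psi \in \QQ(t)(T)$ is regular at $t$.
For each $p \le \infty$ and each $\iota : \QQ(t) \hookrightarrow \Qbar_p$, the function
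$\iota(\Psi)$ is bounded on a disc about $\iota(t)$. For all but finitely many $p$,
it is bounded by $1$ on the open disc of radius $1$. Hence there are constants
$c_p \ge 0$, almost all zero and independent of $f$, such that
\begin{equation} \label{Compare}
\log^+ \frac{1}{|\iota(t-t_f)|_p} \ \le \ \lambda_p(\iota(j_f)) + c_p
\end{equation}
for every $\iota : \Qbar \hookrightarrow \Qbar_p$. Enlarge $S$ so that it contains the
primes dividing $2dM$, the primes of bad reduction of $E$, and the primes with
$c_p \ne 0$.

Next we choose the conductors. Let $\cQ$ consist of $S$, the supersingular primes of
$E$, and the primes at which $E$ has Frobenius field $K$.
By Proposition~\ref{Sparse} and partial summation,
\begin{equation} \label{Converge}
\sum_{p \in \cQ} \frac{1}{p} \ < \ \infty \ , \qquad
\sum_{p \ \text{supersingular}} \frac{\log p}{p} \ < \ \infty \ .
\end{equation}
Let $X$ be large, and let $\cF$ be the set of integers $f = Mm$ in $(X/2,X]$ such that
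$m$ has no prime factor in $\cQ$. The integers $m$ with this property have density
$\prod_{p \in \cQ}(1-1/p) > 0$, so $\#\cF \gg X$. Each $f \in \cF$ is an odd multiple of
$M$, and $\ord_p(f) = \ord_p(M)$ for all $p \in \cQ$.

For $f \in \cF$ and $p \le \infty$, put $L_f = \QQ(t,t_f)$ and
\begin{equation*}
A_p(f) \ = \ \frac{1}{[L_f:\QQ]} \sum_{\iota : L_f \hookrightarrow \Qbar_p}
\log^+ \frac{1}{|\iota(t-t_f)|_p} \ .
\end{equation*}
Here $t \ne t_f$, since $j_E \ne j_f$. The product formula gives $h(1/u) = h(u)$ for
$u \ne 0$. Using $h(j_f) \le \deg(\Phi) \, h(t_f) + O(1)$ and
Proposition~\ref{HeightBd}, we get
\begin{equation} \label{Global}
\sum_{p \le \infty} A_p(f) \ = \ h(t-t_f) \ \ge \ \frac{h(j_f)}{\deg \Phi} - O(1)
\ \ge \ c \log X
\end{equation}
for a constant $c > 0$. As $\iota$ varies, $\iota(j_f)$ takes each value in $J_f$ equally
often. So (\ref{Compare}) gives
\begin{equation} \label{Local}
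h_f A_p(f) \ \le \ \sum_{y \in J_f} \lambda_p(y) \ + \ c_p h_f \ .
\end{equation}
Note that $\sum_{f \in \cF} h_f \le \#J(X) \ll X^2$. Put $J = \bigcup_{f \in \cF} J_f$.
We will bound the sum of (\ref{Local}) over $f$ at four kinds of places, discarding a
bounded number of conductors along the way.

\vskip .1 in
First take $p = \infty$. Choose an element of $J$ nearest to $j_E$, and discard its
conductor. By Proposition~\ref{Spacing}(a), for each $r \le r_0$ at most $CX^2r^2$ of the
remaining elements lie within distance $r$ of $j_E$. The sum of $\lambda_{\infty}(y)$
over the remaining elements is therefore at most
\begin{equation*}
\#J(X) \log(1/r_0) \ + \ \int_0^{r_0} C X^2 r^2 \, \frac{dr}{r} \ \ll \ X^2 \ .
\end{equation*}

Second, suppose $p \in S$ splits in $K$. If $\lambda_p(y) > 0$ for some $y \in J_f$, then
$j_E$ is $p$-integral and has the same reduction as $y$. By Proposition~\ref{Deuring}
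this determines the prime-to-$p$ part of $f$. As $\ord_p(f) = \ord_p(M)$, it can happen
for at most one $f \in \cF$, which we discard.

Third, suppose $p \in S$ does not split in $K$. Let $\nu$ be as in
Proposition~\ref{Spacing}(b), with $e = \ord_p(M)$. Choose $\nu$ elements of $J$ with the
largest values of $\lambda_p$, and discard their conductors. For $n \ge 1$, the
proposition applies to
\begin{equation*}
Y_n \ = \ \{ y \in J : \ord_p(j_E-y) > 12(n-1) \} \ .
\end{equation*}
Either $\#Y_n \le \nu$, in which case all of $Y_n$ has been discarded, or
$\#Y_n \le 16 \nu |d| X^2/p^n$. For each $y \in J$,
\begin{equation} \label{Layers}
\lambda_p(y) \ \le \ 12 \log p \cdot \#\{n \ge 1 : y \in Y_n\} \ .
\end{equation}
Thus the sum of $\lambda_p(y)$ over the remaining elements is $O(X^2)$.

Fourth, suppose $p \notin S$ is inert in $K$. There are infinitely many such primes, so
we cannot afford to discard anything, and this is where (\ref{Sep}) is needed.
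If $E$ is not supersingular at $p$, then $A_p(f) = 0$ by (\ref{Local}) and
Proposition~\ref{Deuring}. If it is, then $p \in \cQ$, so $p \nmid f$ for all
$f \in \cF$. By (\ref{Sep}), the embeddings with $\iota(j_f) \in \QQ_p$ contribute nothing
to $A_p(f)$, and hence
\begin{equation*}
h_f A_p(f) \ \le \ \sum_{y \in J_f \setminus \QQ_p} \lambda_p(y) \ .
\end{equation*}
Define $Y_n$ as before. Since $j_E \in \QQ$, the group $\Gal(\Qbar_p/\QQ_p)$ acts on
$Y_n \setminus \QQ_p$, and it has no fixed point there. So this set cannot have exactly
one element. Proposition~\ref{Spacing}(b), with $e = 0$, now gives
$\#(Y_n \setminus \QQ_p) \le 16|d|X^2/p^n$ for every $n \ge 1$. By (\ref{Layers}),
\begin{equation*}
\sum_{f \in \cF} h_f A_p(f) \ \le \ 192 \, |d| \, X^2 \, \frac{\log p}{p-1} \ .
\end{equation*}
By (\ref{Converge}), the sum of this over all supersingular $p$ is $O(X^2)$.

\vskip .1 in
Let $B(f)$ be the sum of $A_p(f)$ over the places of these four kinds, and let
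$\cF' \subset \cF$ be the set of conductors not discarded. We have shown that
$\#(\cF \setminus \cF') = O(1)$ and $\sum_{f \in \cF'} h_f B(f) \ll X^2$.
By (\ref{ClassNo}),
\begin{equation*}
\sum_{f \in \cF'} B(f) \ \ll \ X \log\log X \ .
\end{equation*}
Hence $B(f) < c \log X$ for all but $o(X)$ of the $f \in \cF$.

For each such $f$, (\ref{Global}) provides a prime $p = p_f \notin S$, split in $K$, with
$A_p(f) > 0$. By (\ref{Local}), $j_E$ has the same reduction at $p$ as some $y \in J_f$.
By Proposition~\ref{Deuring}, the reduction of $E$ at $p$ is ordinary with endomorphism
algebra $K$, so its Frobenius field is $K$. In particular $p \in \cQ \setminus S$, so
$p \nmid f$, and the endomorphism ring of the reduction is $\cO_f$. This proves the last
assertion of the theorem. It also shows that the primes $p_f$ are distinct.

It remains to bound their size. The prime $p_f$ divides the numerator of the nonzero
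rational number $\prod_{y \in J_f}(j_E-y)$, so
\begin{equation*}
\log p_f \ \le \ \sum_{y \in J_f} \log^+|y|_{\infty} + O(h_f) \ .
\end{equation*}
By Proposition~\ref{Spacing}(a), $\sum_f \log p_f \ll X^2 \log X$. There are $\gg X$
primes $p_f$, so at least half of them satisfy $\log p_f \le C_1 X \log X$, for a
constant $C_1$. Thus $\pi_{E,K}(e^{C_1 X \log X}) \gg X$ for all large $X$. Choosing $X$
with $C_1 X \log X = \log x$ completes the proof, assuming Proposition~\ref{Spacing}.
\end{proof}

Several parts of this argument have precedents. Finding special reductions of $E$ among
the prime divisors of $\prod_{y \in J_f}(j_E-y)$ goes back to Elkies \cite{Elkies1}.
Producing new primes by showing that a height outweighs its local terms at the known
places is the method of Baker, Ih and Rumely \cite{BIR} for torsion points, of
Habegger \cite{Habegger} for singular moduli, and of Charles \cite{Charles} for Hecke
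orbits. Charles also avoids exceptionally good approximations by averaging, and passes
from congruences between $j$-invariants to lattices of homomorphisms through the formula
of Gross and Zagier, as we do below. In those three papers finitely many places have to
be controlled. Condition (\ref{Sep}) allows us to control all the supersingular primes
at once.

\subsection{\bf Spacing of singular moduli.} \label{SecSpacing}

We now prove Proposition~\ref{Spacing}. At each place, singular moduli give points on a
surface of constant curvature, and an integrality property keeps the points apart.

\subsubsection{\bf The archimedean case}

If $j(\tau) \in J_f$, then $\tau = (-b+f\sqrt{d})/2a$ for integers $a > 0$, $b$, $c$ with
$b^2-4ac = df^2$. For two such points $\tau, \tau'$, of conductors $f, f' \le X$, the
hyperbolic distance is given by
\begin{equation*}
\cosh \dist(\tau,\tau') \ = \ \frac{2ac'+2a'c-bb'}{|d| f f'} \ .
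\end{equation*}
If $\tau \ne \tau'$ this exceeds $1$, so it is at least $1+1/(|d|X^2)$. Hence there is a
radius $\rho \asymp 1/X$, with $\rho \le 1$, such that the hyperbolic discs of radius
$\rho$ about all these points are disjoint. Each disc has area $\gg X^{-2}$.

Represent each $y \in J(X)$ by a point $\tau$ in the standard fundamental domain. Then
$1/2 \le \Imag \tau \le X\sqrt{|d|}/2$, so the disc about $\tau$ has Euclidean diameter
$O(1)$. If $\Imag \tau \ge U$, the disc lies in the region where
$|\Real z| = O(1)$ and $\Imag z \ge U/3$, which has hyperbolic area $O(1/U)$. So there are
$O(X^2/U)$ points with $\Imag \tau \ge U$. Taking $U = 1/2$ gives $\#J(X) \ll X^2$. Since
$\log^+|j(\tau)| \ll \Imag \tau$ on the fundamental domain, each of the $O(\log X)$ dyadic
ranges for $\Imag \tau$ contributes $O(X^2)$ to $\sum_{y \in J(X)} \log^+|y|_{\infty}$.

Now choose $\tau_0$ with $j(\tau_0) = j_E$. As $j_E \ne 0, 1728$, the function $j$ is
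biholomorphic near $\tau_0$. So there are $r_0$ and $C_2$ such that each $y$ with
$|j_E-y|_{\infty} \le r \le r_0$ equals $j(\tau)$ for some $\tau$ with
$\dist(\tau,\tau_0) \le C_2 r$. If $J(X)$ contains two such $y$, then $\rho \le C_2 r$.
The corresponding discs then all lie in the disc of radius $2C_2r$ about $\tau_0$, so
there are $O(X^2r^2)$ of them. This proves (a). \qed

\subsubsection{\bf The nonarchimedean case}

We will use the following result (\cite{GZ}, Proposition 2.3).

\begin{proposition} \label{GZProp} {\rm (Gross--Zagier)}
Let $W$ be a complete discrete valuation ring of characteristic $0$, with uniformizer
$\varpi$ and algebraically closed residue field of characteristic $p$. Let $A_1, A_2$ be
elliptic curves over $W$, and let $i_k$ be the number of isomorphisms between them over
$W/\varpi^k$. Then
\begin{equation*}
\ord_{\varpi}(j(A_1)-j(A_2)) \ = \ \frac{1}{2} \sum_{k \ge 1} i_k \ .
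\end{equation*}
\end{proposition}

Let $Y$ be as in (b); we can assume it is nonempty. Let $W$ be the ring of integers in a
finite extension of the completed maximal unramified extension of $\QQ_p$, and fix an
embedding of the ring of integers of $K$ in $W$. Taking $W$ large enough, we can assume
that each $y \in Y$ is the invariant of an elliptic curve $A_y/W$, and that all the
endomorphisms and isogenies used below are defined over $W$. Identify $\End(A_y)$ with
$\cO_f$, where $f$ is the conductor of $y$, by means of the action on $\Lie(A_y)$.

Put $k = (n-1)\ord_{\varpi}(p)+1$ and $R = W/\varpi^k$. The ring $R$ has characteristic
$p^n$. Fix $y_0 \in Y$, and put $A = A_{y_0} \otimes R$. For each $y \in Y$ we have
$\ord_{\varpi}(y-y_0) > 12(k-1)$. Each term $i_1, i_2, \ldots$ in
Proposition~\ref{GZProp} is at most $24$, so there is an isomorphism
$A_y \otimes R \cong A$. Choose one, and let $\alpha_y \in \End_R(A)$ be the image of
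$f\sqrt{d} \in \End(A_y)$.

The special fibre $\Abar$ of $A$ is supersingular by Proposition~\ref{Deuring}, and
$\End_R(A)$ injects into $\End(\Abar)$, which is an order in a definite quaternion
algebra $\mathcal{B}$. The elements of trace zero in $\mathcal{B} \otimes \RR$ form a
three-dimensional Euclidean space, with $uu'+u'u = -2\langle u,u' \rangle$. Since
$\alpha_y^2 = df^2 < 0$, the element
\begin{equation*}
u_y \ = \ \frac{\alpha_y}{f\sqrt{|d|}}
\end{equation*}
lies on the unit sphere of this space.

Let $y, y' \in Y$ have conductors $f, f'$. The endomorphism
\begin{equation*}
N \ = \ \alpha_y \alpha_{y'} + \alpha_{y'} \alpha_y
\ = \ -2|d|ff' \langle u_y,u_{y'} \rangle
\end{equation*}
is a rational integer. It acts on the free rank one $R$-module $\Lie(A)$ as
multiplication by $2dff'$. Hence $p^n$ divides the integer
\begin{equation*}
N - 2dff' \ = \ 2|d|ff'(1-\langle u_y,u_{y'} \rangle)
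\ = \ |d| f f' \, \|u_y-u_{y'}\|^2 \ .
\end{equation*}
(Divisibility arguments of this kind, for two quadratic orders in one quaternion order,
appear in \cite{GZ} and \cite{Kaneko}.) So distinct points $u_y$ are at distance at least
$s$, where $s^2 = p^n/(|d|X^2)$. If there are two or more of them, then $s \le 2$, and
the open spherical caps of chordal radius $s/2$ about them are disjoint. Each cap has
area $\pi s^2/4$. Thus
\begin{equation*}
\#\{u_y : y \in Y\} \ \le \ \max(1, \, 16|d|X^2/p^n) \ .
\end{equation*}

It remains to show that $y \mapsto u_y$ is at most $\nu$-to-one. Note that $u_y$
determines the embedding $K = \End(A_y) \otimes \QQ \hookrightarrow \mathcal{B}$.

If $e = 0$, then $\cO_f \otimes \ZZ_p$ is the ring of integers $\cO_{K,p}$ of the field
$K \otimes \QQ_p$. The formal group of $A_y$ is a formal $\cO_{K,p}$-module of height one.
It lifts the formal group of $\Abar$, with the $\cO_{K,p}$-action determined by $u_y$.
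Such a lifting is unique: it is the canonical lifting of (\cite{Gross}, \S2). By the
Serre--Tate theorem, $u_y$ determines $A_y$, and hence $y$.

If $e > 0$, there is a cyclic isogeny $A_y \rightarrow A_y^*$ of degree $p^e$ with
$\End(A_y^*) = \cO_{f/p^e}$. Since $\Abar$ is supersingular, the reduction of this
isogeny is purely inseparable. It therefore identifies the special fibre of $A_y^*$ with
the Frobenius twist $\Abar^{(p^e)}$, and the resulting embedding
$K \hookrightarrow \End(\Abar^{(p^e)}) \otimes \QQ$ depends only on $u_y$. By the previous
paragraph, $u_y$ determines $j(A_y^*)$. The generic fibre of $A_y$ is a quotient of that of
$A_y^*$ by a cyclic subgroup of order $p^e$, so there are at most
$p^e+p^{e-1} \le 2p^e$ possibilities for $y$. This proves (b). \qed

\section{\bf The weak Lang--Trotter conjecture and the discriminant.}

\subsection{\bf Square roots in ring class fields}

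Let $\delta$ be the squarefree integer for which $\Delta/\delta$ is a square. For any
Weierstrass equation one has $j-1728 = c_6^2/\Delta$, so
\begin{equation} \label{SquareE}
\delta \, (j_E-1728) \quad \text{is a nonzero square in $\QQ$} \ .
\end{equation}

We first express (A) and (B) as congruences. Condition (A) says that $\delta > 0$,
$\delta \equiv 1 \pmod 4$, and $d$ is odd. If $d$ is odd, then $K(\sqrt{\delta})/K$ is
unramified above $2$ exactly when $\delta \equiv 1 \pmod 4$. If $d$ is even, it is
unramified above $2$ exactly when $\delta$ is one of $1, 5, d, 5d$ modulo squares in
$\QQ_2^{\times}$. Hence (B) says that $\delta < 0$ and that $(d,\delta)$ is as in one of the
rows of the following table.
\begin{equation*}
\begin{array}{|l|l||c|l|} \hline
\qquad d & \qquad \delta & \ a \ & \qquad n \\ \hline
\text{odd} & 3 \bmod 4 & 1 & 3 \bmod 4 \\
\text{odd} & \text{even} & 2 & 4 \bmod 8 \\
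4 \bmod 8 & \text{even} & 1 & 4 \bmod 8 \\
0 \bmod 8 & 3 \bmod 4, \ \text{or} \ |d|/4 \bmod 8 & 0 & |d|/4 \bmod 8 \\ \hline
\end{array}
\end{equation*}
In case (B) define $a$ by the table, and in case (A) put $a = 0$. Let $\delta_0$ be the
product of the odd primes dividing $\delta$, and put
\begin{equation*}
M \ = \ 3 \cdot 2^a \, \delta_0 \ .
\end{equation*}
(The factor $3$ only serves to exclude $f = 1$.) Let $f$ be an odd multiple of $M$. In case
(A) the discriminant $df^2$ is odd. In case (B) it equals $-4n$, with $n$ as in the last
column of the table.

\begin{proposition} \label{SquareProp}
Assume {\rm (A)} or {\rm (B)}, and let $f$ be an odd multiple of $M$. Then
$d \, \delta \, (j_f-1728)$ is a nonzero square in $\QQ(j_f)$.
\end{proposition}

Before proving this, we comment on the hypotheses of Theorem~\ref{MainThm}.

\vskip .1 in
1) The sign of $\Delta$ is essential to the method. If the congruences are kept and the
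sign of $\delta$ is reversed, the proof below shows that $\delta(j_f-1728)$ is itself a
square in $\QQ(j_f)$, and this places no restriction on inert primes. The contrast can
already be seen for the singular modulus $-3375$, of discriminant $-7$. If
$j_E = 1728+s^2$, then $j_E+3375 = s^2+7 \cdot 27^2$ is a norm from $\QQ(\sqrt{-7})$.
If $j_E = 1728-7s^2$, then $j_E+3375 = 7(27-s)(27+s)$, which can have any prime factor.

\vskip .1 in
2) Curves with complex multiplication must be excluded. The curve $y^2 = x^3-x$ has
$\Delta = 64$, so it satisfies (A) whenever $d$ is odd. But its Frobenius field at every
ordinary prime is $\QQ(i)$.

\begin{proof}[Proof of Proposition \ref{SquareProp}]
Put $\theta = \delta(j_f-1728)$. In case (A) we have $j_f = j((1+f\sqrt{d})/2) \le 0$ and
$\delta > 0$. In case (B) we have $j_f = j(\sqrt{-n}) > 1728$ and $\delta < 0$. So
$\theta < 0$ in both cases, and $\theta$ is not a square in the real field $\QQ(j_f)$.
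We will show that it is a square in $H_f = \QQ(j_f)(\sqrt{d})$. It then follows that
$d\theta$ is a square in $\QQ(j_f)$.

By the Chebotarev density theorem, it suffices to show that $\theta$ is a square modulo all
but finitely many primes $\fq$ of $H_f$ whose residue field is a prime field $\FF_q$.
Let $E_f : y^2 = g(x)$ be a model of $\CC/\cO_f$ over $H_f$, with $g$ a monic cubic.
Omitting finitely many $\fq$, we can assume that $q \nmid 2df$, that this model has good
reduction at $\fq$, and that $\theta$ is a unit at $\fq$. As $K \subset H_f$, the prime $q$
splits in $K$. By Deuring's theory, reduction identifies $\cO_f$ with the endomorphism
ring of the reduced curve. Thus Frobenius is an element $\pi \in \cO_f$ of norm $q$, and
the $2$-torsion of the reduced curve is isomorphic to $\cO_f/2\cO_f$ as an $\cO_f$-module.

Up to squares, $j_f-1728$ is the discriminant of $g$. Its quadratic character modulo $\fq$
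is therefore the sign $\varepsilon$ of the permutation which $\pi$ induces on the three
nonzero elements of $\cO_f/2\cO_f$. We must show that
$\varepsilon = \big(\frac{\delta}{q}\big)$.

Write $\delta = \delta_2 \prod_{\ell | \delta_0} \ell^*$, where
$\ell^* = (-1)^{(\ell-1)/2}\ell$. Then $\delta_2 = 1$, $-1$, $2$ or $-2$ according as
$\delta$ is $1 \bmod 4$, $3 \bmod 4$, $2 \bmod 8$ or $6 \bmod 8$. Each prime
$\ell \mid \delta_0$ divides $f$, so $\pi$ is congruent to a rational integer modulo
$\ell \cO_1$, and $q$ is a square modulo $\ell$. By quadratic reciprocity
$\big(\frac{\ell^*}{q}\big) = 1$. Hence
\begin{equation*}
\Big(\frac{\delta}{q}\Big) \ = \ \Big(\frac{\delta_2}{q}\Big) \ .
\end{equation*}

In case (A), the ring $\cO_f/2\cO_f$ is $\FF_4$ or $\FF_2 \times \FF_2$. Its unit group has
odd order, so $\varepsilon = 1$. Since $\delta_2 = 1$, we are done.

In case (B), write $\pi = v + w\sqrt{-n}$ with $v, w \in \ZZ$, so that $q = v^2+nw^2$. The
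ring $\cO_f/2\cO_f$ is isomorphic to $\FF_2[z]/(z^2)$, and its nontrivial unit acts as a
transposition. Hence $\varepsilon = (-1)^w$.

If $n \equiv 3 \pmod 4$, then $\delta_2 = -1$, and $q \equiv (-1)^w \pmod 4$, as required.

In the other rows of the table $n$ is even, so $v$ is odd. If $w$ is even, then
$q \equiv 1 \pmod 8$ and $\big(\frac{\delta_2}{q}\big) = 1$. If $w$ is odd, then
$q \equiv 1+n \pmod 8$, and the table leaves three possibilities modulo $8$:
\begin{equation*}
\begin{array}{lll}
n \equiv 4, & q \equiv 5, & \delta_2 \in \{2,-2\} \ ; \\
n \equiv 2, & q \equiv 3, & \delta_2 \in \{-1,2\} \ ; \\
n \equiv 6, & q \equiv 7, & \delta_2 \in \{-1,-2\} \ .
\end{array}
\end{equation*}
In each of them $\big(\frac{\delta_2}{q}\big) = -1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MainThm} in cases {\rm (A)} and {\rm (B)}]
Apply Theorem~\ref{Criterion} with $\Phi(T) = T$, $t = j_E$, $t_f = j_f$, and $M$ as above.
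Let $S$ consist of $2$ and the primes at which $j_E-1728$ is not a unit.
Suppose (\ref{Sep}) fails for an inert prime $p \notin S$, so that $y = \iota(j_f)$ lies in
$\QQ_p$ and $|j_E-y|_p < 1$. Then $j_E-1728$ and $y-1728$ are congruent units of $\ZZ_p$,
so their product is a square in $\QQ_p$. On the other hand, (\ref{SquareE}) and
Proposition~\ref{SquareProp} give (\ref{Intro2}), so $d$ times this product is also a square
in $\QQ_p$. Thus $d$ is a square in $\QQ_p$, which is impossible since $p$ is inert.
\end{proof}

When $\delta = 1$, Proposition~\ref{SquareProp} is Weber's theorem on the class invariant
$\gamma_3 = \sqrt{j-1728}$; see \cite{Birch}. The computation of
$\big(\frac{\delta}{q}\big)$ is genus theory. That $\sqrt{\Delta}$ ties the $2$-torsion of
every elliptic curve over $\QQ$ to a cyclotomic field was observed by Serre
(\cite{Serre}, \S5.5). Taking $f$ divisible by $\delta_0$ is what brings this relation
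to bear on $j_f$.

\subsection{\bf The field generated by the square root of the discriminant.}

In case (C) we use the Legendre parameter in place of $j$.

\begin{proof}[Proof of Theorem \ref{MainThm} in case {\rm (C)}]
Let
\begin{equation*}
\Phi(T) \ = \ \frac{256 \, (T^2-T+1)^3}{T^2(T-1)^2} \ .
\end{equation*}
The curve $y^2 = (x-e_1)(x-e_2)(x-e_3)$ has invariant
$\Phi\big((e_3-e_1)/(e_2-e_1)\big)$.

Write $E$ in this form, with a cubic in $\QQ[x]$. Since $\Delta < 0$, we can take $e_1$ real
and $e_3 = \overline{e_2}$. Then $t = (e_3-e_1)/(e_2-e_1)$ satisfies $\Phi(t) = j_E$ and
$\overline{t} = 1/t$. The field $\QQ(e_1,e_2,e_3)$ is either $K$, or a cyclic cubic
extension of $K$ which is dihedral over $\QQ$. In either case it lies in a ring class
field $H_{f_0}$ (\cite{Cox}, Theorem 9.18). Put $M = 2f_0$, so that $t \in H_f$ for every
multiple $f$ of $M$.

For such an $f$, let $E_f : y^2 = (x-e_1')(x-e_2')(x-e_3')$ be a model of $\CC/\cO_f$ over
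$\QQ(j_f)$. As $f$ is even, $\cO_f/2\cO_f \cong \FF_2[z]/(z^2)$. So $E_f$ has exactly one
subgroup of order $2$ which is stable under all endomorphisms, and by uniqueness this
subgroup is defined over $\QQ(j_f)$. Number the roots so that it is generated by
$(e_3',0)$, and put $t_f = (e_3'-e_1')/(e_2'-e_1')$. Then $\Phi(t_f) = j_f$, and
\begin{equation} \label{Swap}
\sigma(t_f) \in \{t_f, \, 1-t_f\} \qquad
\text{for all $\sigma \in \Gal(\Qbar/\QQ(j_f))$} \ .
\end{equation}

Since $j_E \ne 0, 1728$, the number $\beta = (t^2-1)(t^2-t+1)$ is nonzero. Let $S$ be the
finite set of primes above which $t$ or $\beta$ fails to be a unit. Suppose (\ref{Sep})
fails for an inert prime $p \notin S$ and an embedding $\iota$. Thus
$\iota(j_f) \in \QQ_p$, and $\iota(t) \equiv \iota(t_f)$ modulo the maximal ideal.

As $p$ is inert, some $\phi \in \Gal(\Qbar_p/\QQ_p)$ moves $\iota(\sqrt{d})$. The
automorphism $\sigma = \iota^{-1}\phi\,\iota$ of $\Qbar$ fixes $j_f$ and is nontrivial on
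$K$, so it agrees with complex conjugation on $H_f = K(j_f)$. In particular
$\sigma(t) = 1/t$. Applying $\phi$ to the congruence and using (\ref{Swap}), we find that
\begin{equation*}
\iota(1/t) \equiv \iota(t) \qquad \text{or} \qquad \iota(1/t) \equiv \iota(1-t) \ .
\end{equation*}
Either way $|\iota(\beta)|_p < 1$, contradicting $p \notin S$. So Theorem~\ref{Criterion}
applies. This completes the proof of Theorem~\ref{MainThm}.
\end{proof}

\subsection{\bf Proportions and an example.}

\begin{proof}[Proof of Corollary \ref{MainCor}]
Each elliptic curve over $\QQ$ has a unique equation $y^2 = x^3+Ax+B$ with $A, B \in \ZZ$
such that no prime $p$ satisfies both $p^4 \mid A$ and $p^6 \mid B$. Its naive height is
$\max(4|A|^3,27B^2)$, and $\Delta = -16(4A^3+27B^2)$. By counting lattice points and sieving
for minimality, one sees that congruence conditions modulo $8$ are asymptotically
independent of the signs of $A$ and $\Delta$. The curves with complex multiplication have
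density zero. In fact, almost all curves have Galois image as large as possible
\cite{Jones}.

(a) Suppose $A > 0$, $A$ is odd, and $B = 2b$ with $b$ odd. Then
$\Delta/64 = -(A^3+27b^2)$ is negative and congruent to $-(A+3)$ modulo $8$. So $\delta < 0$,
with $\delta \equiv 2 \pmod 8$ if $A \equiv 3 \pmod 8$, and $\delta \equiv 6 \pmod 8$ if
$A \equiv 7 \pmod 8$. Both sets of curves have positive density. By the table, for any $K$
condition (B) holds on at least one of them.

(b) The proportion of curves with $\Delta > 0$ is
$\frac{1}{2}\int_0^1 u^{3/2} \, du = 1/5$. The other $4/5$ satisfy (C) with
$K = \QQ(\sqrt{\Delta})$. Among the curves with $\Delta > 0$, at least half have $B$ odd.
For these $\Delta/16 \equiv 1 \pmod 4$, so (A) holds whenever $d$ is odd. The total is at
least $4/5+1/10 = 9/10$.

(c) The curve $E : y^2 = x(x+4)(x+9)$ has $j_E = 16 \cdot 61^3/2025 \notin \ZZ$, so it has
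no complex multiplication. Isogenous curves have the same Frobenius fields. If $e_1,e_2,e_3$
are rational, the quotient of $y^2 = (x-e_1)(x-e_2)(x-e_3)$ by the point $(e_1,0)$ has
discriminant $(e_1-e_2)(e_1-e_3)$ modulo squares. Thus the quotient of $E$ by $(-4,0)$ has
$\delta = -5$. The quotient of $E$ by $(0,0)$ is $y^2 = x(x-1)(x-25)$, and its quotient by
$(1,0)$ has $\delta = -6$. By the table, (B) holds for $\delta = -5$ when $d$ is odd or
divisible by $8$, and for $\delta = -6$ when $d \equiv 4 \pmod 8$. These cases cover
every $K$.
\end{proof}

\end{document}
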